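\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\mincut}{\operatorname{mincut}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nt}[1]{\lVert #1\rVert}

\title{Tree Cut Sparsifiers of Optimal Quality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tree cut sparsifier of a weighted graph is a single weighted tree that
approximates all cuts of the graph at once. The approximation factor is called
its quality. The best quality attainable for all $n$-vertex graphs was known to
lie between $\Omega(\log n)$ and $O(\log n\log\log n)$, where the upper bound
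was proved by R\"acke and Shah in 2014.

We show that the answer is $\Theta(\log n)$. More generally, the cuts between
any $k$ terminals of a graph are approximated by one tree within a factor
$O(\log k)$.

For planar graphs, and for graphs excluding any fixed minor, we obtain the
optimal quality $O(\log k)$ for multicommodity flows as well. Here the tree is
found in time polynomial in the size and the total integer weight of the graph.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be an undirected graph with $n$ vertices and positive edge
weights, and let $\Gamma\subseteq V$ be a set of $k\ge2$ \emph{terminals}. For
a weighted graph $F$ whose vertex set contains $\Gamma$, and for
$X\subseteq\Gamma$, let $\mincut_F(X)$ be the least weight of a cut of $F$ that
separates $X$ from $\Gamma\setminus X$. A tree $T$ with nonnegative edge
weights and with $\Gamma\subseteq V(T)$ is a \emph{tree cut sparsifier of
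quality $\alpha$} if
\[
 \mincut_G(X)\le\mincut_T(X)\le\alpha\cdot\mincut_G(X)
 \qquad\text{for all }X\subseteq\Gamma .
\]
It is a \emph{tree flow sparsifier of quality $\alpha$} if two conditions hold
for multicommodity demands between terminals. A demand routable in $G$ with
congestion one must be routable in $T$ with congestion one, and a demand
routable in $T$ with congestion one must be routable in $G$ with congestion
$\alpha$. A flow sparsifier is also a cut sparsifier of the same quality. The
most studied case is $\Gamma=V$, where tree cut sparsifiers are equivalent to
hierarchical congestion approximators for single-commodity
flows~\cite{HMR25}.

R\"acke~\cite{Rae02} discovered that every graph has a tree flow sparsifier of
quality $O(\log^3n)$. Efficient constructions were given by Bienkowski,
Korzeniowski and R\"acke~\cite{BKR03} and, with quality
$O(\log^2n\log\log n)$, by Harrelson, Hildrum and Rao~\cite{HHR03}. For cuts,
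R\"acke and Shah~\cite{RS14} proved that quality $O(\log n\log\log n)$ is
always attainable. This is still the bound on which recent applications
rely~\cite{HO26,Lee26}. For flows in graphs excluding a fixed minor, the known
bound is also $O(\log n\log\log n)$ (see~\cite[Table~1]{HMR25}).

The known lower bound is $\Omega(\log n)$; see Henzinger, M\"unk and
R\"acke~\cite{HMR25} and the discussion in~\cite{BJS26}. R\"acke~\cite{Rae08}
achieved $O(\log n)$ with a convex combination of many trees. A single tree is
a stronger object, and some applications need one~\cite{BFK14,HMR25}. It has
remained open whether a single tree can reach the lower bound.

\paragraph{Our results.}
In Section~\ref{sec:cuts} we close the gap for cuts.

\begin{theorem}\label{thm:main}
Every weighted graph with $k$ terminals has a tree cut sparsifier of quality at
most $736(\lceil\log_2k\rceil+1)$ and height at most $\lceil\log_2k\rceil$.
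\end{theorem}

Like the bound of R\"acke and Shah that it improves, Theorem~\ref{thm:main} is
an existence statement. In Section~\ref{sec:minor} we show that excluding a
minor makes the construction efficient and extends it to flows. We make neither
claim for general graphs.

\begin{theorem}\label{thm:minor}
Fix a graph $H$. Given an $H$-minor-free graph with $n$ vertices, $k$ terminals
and positive integer edge weights of total $M$, one can compute a tree flow
sparsifier of quality $O_H(\log k)$ in time polynomial in $n+M$.
\end{theorem}

Both bounds are optimal up to a constant factor, already for square grids. For
completeness, Section~\ref{sec:lower} contains a short proof of this known lower
bound.

\paragraph{Sketch of the construction.}
Our starting point is the partition with controlled boundaries that Atalig,
Chrobak, Kolman and Tiwary~\cite{ACKT26} use to approximate spanning tree
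congestion. They measure a partition by the total boundary of its parts and
improve it by \emph{swaps}. A swap takes a set out of the current parts and
makes it a new part. When no swap helps, the weight cut inside a set is bounded
in terms of the boundary of that set, simultaneously for all eligible sets.
Related exchange arguments appear already in~\cite{BKR03,HHR03}.

We apply such swaps level by level. A part at level $i$ may contain at most
$2^i$ terminals. Its \emph{rate} $p$ is the fraction of this allowance that it
uses, and its boundary enters the potential with the factor $1+p$. Minimizing
the potential has two effects. The edges cut inside a part at the next level,
together with $p$ times its boundary, are well connected within the part. And
if $p\le1/2$, the next level increases the boundary by a factor of at most
$1+2p$. A part of small rate thus has a weak guarantee, but its boundary also
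grows slowly.

Connectivity requirements that depend on the size of a part go back
to~\cite{HHR03,RS14}. There the requirement is enforced once, when the part is
created, and paying for it leads to a harmonic sum of order $\log\log n$. We
instead collect the weak guarantees over consecutive levels. A part becomes a
node of the tree only when the rates since the previous node add up to more than
$1/2$. Between two nodes the boundary grows by a constant factor, while the
guarantees add up to a constant fraction of the boundary.
Lemma~\ref{lem:tree} makes this accounting precise for an arbitrary metric, so
it serves for both theorems.

\paragraph{Preliminaries.}
Edge weights are denoted by $\omega$, and $L=\lceil\log_2k\rceil$. For
$S\subseteq V$, let $\nt S=|S\cap\Gamma|$, and let $b(S)$ be the weight of the
edges with exactly one end in $S$. For $v\in S$, let $\beta_S(v)$ be the weight
of the edges from $v$ to $V\setminus S$. Functions on vertices are extended to
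sets by summation, so that $\beta_S(S)=b(S)$. For $Z\subseteq S$, let
$\cut_S(Z)$ be the weight of the edges between $Z$ and $S\setminus Z$. We call
$Z$ \emph{light in $S$} if $\nt Z\le\nt S/2$.

By a \emph{metric} we mean a pseudometric: distinct vertices may have distance
zero. For a metric $d$, put
\[
 \vol_d(S)=\sum_{uv\in E(G[S])}\omega(uv)\,d(u,v).
\]

The proof of Theorem~\ref{thm:main} uses no outside results. For
Theorem~\ref{thm:minor} we need two. The first is linear programming duality
for multicommodity flows. Sums over $\{u,v\}$ run over unordered pairs.

\begin{theorem}[\cite{Iri71,OK71}]\label{thm:duality}
A demand $D$ is routable in $G$ with congestion $\alpha$ if and only if
$\sum_{\{u,v\}}D(u,v)\,d(u,v)\le\alpha\vol_d(V)$ for every metric $d$ on $V$.
\end{theorem}

The second is the constant flow--cut gap for product demands in graphs
excluding a minor, due to Klein, Plotkin and Rao. For the version with vertex
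weights see also~\cite{Rab08,FHL08}.

\begin{theorem}[\cite{KPR93}]\label{thm:kpr}
For every graph $H$ there are a constant $\gamma\ge1$ and a polynomial-time
algorithm with the following property. The input is a weighted $H$-minor-free
graph $G[S]$, rational vertex weights $\pi\ge0$ with $\pi(S)>0$, and a rational
$\alpha>0$. The algorithm either returns a set $Z\subseteq S$ with
\[
 \alpha\cut_S(Z)<\frac{\pi(Z)\,\pi(S\setminus Z)}{\pi(S)},
\]
or correctly reports that every metric $d$ on $S$ satisfies
\begin{equation}\label{eq:certificate}
 \sum_{\{u,v\}\subseteq S}\frac{\pi(u)\pi(v)}{\pi(S)}\,d(u,v)
 \le\gamma\alpha\vol_d(S).
\end{equation}
\end{theorem}

\section{An $O(\log k)$ Bound for Cuts in All Graphs}\label{sec:cuts}

The construction has two phases. The first builds a laminar decomposition with
$L+1$ levels. The second chooses which of its members become nodes of the tree.

\paragraph{Clusters.}
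A \emph{cluster} is a set $S\subseteq V$ together with a \emph{level}
$i\in\{0,\ldots,L\}$ such that $1\le\nt S\le2^i$. We suppress the level in the
notation, but the same set at two different levels counts as two clusters. The
\emph{rate} of the cluster is
\[
 p(S)=\nt S/2^i\in(0,1].
\]

\subsection{Partitioning One Cluster}

Fix a cluster $S$ of level $i\ge1$ and put $m=2^{i-1}$. A partition $\CP$ of $S$
is \emph{admissible} if $\nt A\le m$ for all $A\in\CP$. The partition into
singletons is always admissible. Parts need not be connected, and they need not
contain terminals. For a part $A$ write $p(A)=\nt A/m$, and define the
\emph{potential}
\begin{equation}\label{eq:potential}
 \Phi(\CP)=\sum_{A\in\CP}\bigl(1+p(A)\bigr)\,b(A).
\end{equation}
For $v\in S$, let $A(v)$ be its part, and let $\xi_\CP(v)$ be the weight of the
edges from $v$ to $S\setminus A(v)$. Then
\begin{equation}\label{eq:inherit}
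 \beta_{A(v)}(v)=\beta_S(v)+\xi_\CP(v).
\end{equation}

For a nonempty $Z\subseteq S$, the \emph{$Z$-swap} replaces every part $A$ by
$A\setminus Z$, discards empty parts, and adds the part $Z$. We write
$\Delta\Phi$ for the resulting change of the potential. Two kinds of swaps are
needed.

\begin{lemma}[Swaps]\label{lem:swaps}
Let $\CP$ be an admissible partition of $S$.
\begin{enumerate}
\item[(a)] If $\emptyset\ne Z\subsetneq A\in\CP$, then the $Z$-swap gives an
admissible partition, and
\[
 \Delta\Phi\le3\cut_A(Z)
 -\frac{\beta_A(Z)\,\nt{A\setminus Z}+\beta_A(A\setminus Z)\,\nt Z}{m}.
\]
\item[(b)] If $Z\ne\emptyset$ is light in $S$, then the $Z$-swap gives an
admissible partition, and
\[
 \Delta\Phi\le4\cut_S(Z)+p(S)\beta_S(Z)-\xi_\CP(Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The swap splits $A$ into $Z$ and $A\setminus Z$, so admissibility is
preserved. The boundaries of the two pieces are $\beta_A(Z)+\cut_A(Z)$ and
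$\beta_A(A\setminus Z)+\cut_A(Z)$, whereas
$b(A)=\beta_A(Z)+\beta_A(A\setminus Z)$. In~\eqref{eq:potential}, the
coefficient of $\beta_A(Z)$ therefore drops by $\nt{A\setminus Z}/m$, and that
of $\beta_A(A\setminus Z)$ drops by $\nt Z/m$. The new term $\cut_A(Z)$ has
coefficient $2+p(A)\le3$.

(b) We have $\nt Z/m\le\nt S/(2m)=p(S)\le1$, which gives admissibility.
By~\eqref{eq:inherit},
\[
 \Phi(\CP)=\sum_{v\in S}\bigl(1+p(A(v))\bigr)
 \bigl(\beta_S(v)+\xi_\CP(v)\bigr).
\]
For $v\notin Z$, the first factor is at most $2$ and does not increase. The
second factor increases by at most the weight of the edges from $v$ to $Z$.
These vertices thus add at most $2\cut_S(Z)$ to the potential.

The vertices of $Z$ contribute at least $\beta_S(Z)+\xi_\CP(Z)$ before the swap.
Afterwards they contribute
\[
 \bigl(1+\nt Z/m\bigr)\bigl(\beta_S(Z)+\cut_S(Z)\bigr)
 \le\bigl(1+p(S)\bigr)\beta_S(Z)+2\cut_S(Z).
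\]
Adding the two changes gives the bound.
\end{proof}

\subsection{Building the Laminar Decomposition}

A \emph{laminar decomposition} is a rooted tree of clusters obtained as follows.
The root is $V$, at level $L$. For every cluster $S$ of level $i\ge1$ we choose
an admissible partition $\CP_S$. The children of $S$ are the parts of $\CP_S$
that contain a terminal, taken at level $i-1$.

Clusters of the same level are disjoint. The leaves are the clusters of level
$0$. Each leaf contains exactly one terminal and has rate $1$, and each terminal
lies in exactly one leaf.

Put $\xi_S=\xi_{\CP_S}$, with $\xi_S=0$ if $S$ is a leaf. The vertex weights
that we will control are
\begin{equation}\label{eq:nu}
 \nu_S=\xi_S+p(S)\,\beta_S .
\end{equation}
We call the decomposition \emph{slow} if
\begin{equation}\label{eq:slow}
 \xi_S(S)\le2p(S)\,b(S)\qquad\text{for every cluster $S$ with }p(S)\le1/2 .
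\end{equation}
A cluster with $p(S)\le1/2$ is not a leaf, and its trivial partition $\{S\}$ is
admissible, with potential $(1+2p(S))\,b(S)$. By~\eqref{eq:inherit} we also have
$\Phi(\CP_S)\ge b(S)+\xi_S(S)$. Hence
\begin{equation}\label{eq:slow-test}
 \Phi(\CP_S)\le\Phi(\{S\})\quad\Longrightarrow\quad\xi_S(S)\le2p(S)\,b(S).
\end{equation}

\begin{lemma}[Laminar decomposition]\label{lem:laminar}
Suppose that every $\CP_S$ minimizes $\Phi$ among the admissible partitions of
$S$. Then the decomposition is slow, and
\[
 \nu_S(Z)\le16\cut_S(Z)
 \qquad\text{for every cluster $S$ and every $Z$ that is light in $S$.}
\]
\end{lemma}

\begin{proof}
Slowness follows from~\eqref{eq:slow-test}. Let $Z\ne\emptyset$ be light in a
cluster $S$ of level $i$. Since $S$ contains a terminal, $Z\ne S$. We first show
that
\begin{equation}\label{eq:boundary}
 p(S)\beta_S(Z)\le6\cut_S(Z).
\end{equation}
For the root, $\beta_S=0$. Any other cluster $S$ is a part of the partition of
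its parent, and the $Z$-swap does not improve that partition.
Lemma~\ref{lem:swaps}(a), applied to the parent, gives
\[
 3\cut_S(Z)\ge\beta_S(Z)\,\nt{S\setminus Z}/2^i\ge p(S)\beta_S(Z)/2,
\]
which is~\eqref{eq:boundary}. This finishes the proof for a leaf. If $S$ is not
a leaf, the $Z$-swap does not improve $\CP_S$ either. By
Lemma~\ref{lem:swaps}(b) and~\eqref{eq:boundary},
\[
 \xi_S(Z)\le4\cut_S(Z)+p(S)\beta_S(Z)\le10\cut_S(Z).
\]
Adding~\eqref{eq:boundary} gives the claim.
\end{proof}

\subsection{Choosing the Nodes of the Tree}

Given a laminar decomposition, write $A^\uparrow$ for the parent of a non-root
cluster $A$. Algorithm~\ref{alg:tree} marks every cluster as \emph{retained} or
\emph{dropped}. The counter $h$ records the sum of the rates since the last
retained cluster.

\begin{algorithm}[ht]
\caption{\textsc{BuildTree}}\label{alg:tree}
\begin{algorithmic}[1]
\State Retain the root and set $h(\text{root})\gets0$
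\ForAll{non-root clusters $A$, parents before children}
  \If{$h(A^\uparrow)+p(A)>1/2$}
    \State Retain $A$ and set $h(A)\gets0$
  \Else
    \State Drop $A$ and set $h(A)\gets h(A^\uparrow)+p(A)$
  \EndIf
  \State $\widehat A\gets$ the nearest retained proper ancestor of $A$
\EndFor
\State Join each retained non-root cluster $A$ to $\widehat A$ by an edge of
weight $b(A)$
\State \Return the resulting tree $T$ on the retained clusters
\end{algorithmic}
\end{algorithm}

Let $\CR$ be the set of retained clusters, and let $\CR'$ be $\CR$ without the
root. We always have $0\le h\le1/2$, and every dropped cluster has rate at most
$1/2$. In particular, all leaves are retained. We identify each terminal with
the leaf containing it. The height of $T$ is at most $L$.

One direction of the approximation is standard; its proof is in
Appendix~\ref{app:dominate}.

\begin{lemma}\label{lem:dominate}
For every $X\subseteq\Gamma$ we have $\mincut_G(X)\le\mincut_T(X)$. Every demand
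between terminals that is routable in $G$ with congestion one is routable in $T$
with congestion one.
\end{lemma}

For the other direction we map the nodes of $T$ to vertices of $G$. The next
lemma bounds the weighted length of the image using only the weights $\nu_S$,
even though these may contain a very small fraction of each boundary.

\begin{lemma}[Adding the guarantees of the levels]\label{lem:tree}
Let $T$ be obtained from a slow laminar decomposition, and let $d$ be a metric
on $V$. For every cluster $S$ choose a vertex $c_S\in V$, taking for a leaf its
terminal. Put
\[
 g_S=\sum_{v\in S}\nu_S(v)\,d(v,c_S),\qquad g=\sum_Sg_S,
\]
where the last sum is over all clusters, retained or dropped. Then there are
vertices $q_S\in V$, again equal to the terminal for every leaf, such that
\[
 \sum_{A\in\CR'}b(A)\,d(q_A,q_{\widehat A})\le46\,g .
\]
\end{lemma}

\begin{proof}
For a cluster $S$ and a vertex $q\in V$, define
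\[
 B_S(q)=\sum_{v\in S}\beta_S(v)\,d(v,q),\qquad
 I_S(q)=\sum_{v\in S}\xi_S(v)\,d(v,q),\qquad
 \mu_S=\min_{q\in V}B_S(q).
\]
Thus $g_S=I_S(c_S)+p(S)B_S(c_S)$. This identity, the triangle inequality,
and~\eqref{eq:inherit} give, respectively,
\begin{align}
 p(S)\,\mu_S&\le g_S,\label{eq:pay}\\
 b(S)\,d(q,q')&\le B_S(q)+B_S(q'),\label{eq:triangle}\\
 \sum_{A:\,A^\uparrow=S}B_A(q)&\le B_S(q)+I_S(q),\label{eq:children}
\end{align}
for all $q,q'\in V$. If $p(S)\le1/2$, then by~\eqref{eq:slow}
and~\eqref{eq:triangle}, every $q\in V$ satisfies
\begin{equation}\label{eq:growth}
\begin{split}
 I_S(q)&\le I_S(c_S)+\xi_S(S)\,d(c_S,q)\\
 &\le I_S(c_S)+2p(S)\bigl(B_S(c_S)+B_S(q)\bigr)
 \le2p(S)B_S(q)+2g_S .
\end{split}
\end{equation}

\emph{Choosing the vertices.}
If $p(S)>1/2$, put $q_S=c_S$; this case includes all leaves. Otherwise let $q_S$
be a vertex with $B_S(q_S)=\mu_S$. In both cases,
\begin{equation}\label{eq:W}
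 W_S:=B_S(q_S)+I_S(q_S)\le\mu_S+4g_S .
\end{equation}
Indeed, in the first case $W_S\le2g_S$. In the second case,
\eqref{eq:growth} gives $W_S\le\mu_S+2p(S)\mu_S+2g_S$, and we
apply~\eqref{eq:pay}. Taking $q=q_S$ in~\eqref{eq:children}, we obtain
\begin{equation}\label{eq:mu-children}
 \sum_{A:\,A^\uparrow=S}\mu_A\le\mu_S+4g_S .
\end{equation}

\emph{Summing over the retained clusters.}
By the rule of Algorithm~\ref{alg:tree}, every non-root cluster $A$ satisfies
\[
 h(A)+\tfrac12\,[A\in\CR]\le h(A^\uparrow)+p(A),
\]
where the bracket is $1$ if $A$ is retained and $0$ otherwise. Multiply this by
$\mu_A$ and sum over $A$. The root has $\mu=0$, so it may be included on the
left. By~\eqref{eq:mu-children} and~\eqref{eq:pay},
\[
 \sum_Sh(S)\mu_S+\frac12\sum_{S\in\CR}\mu_S
 \le\sum_Sh(S)(\mu_S+4g_S)+g .
\]
The terms $h(S)\mu_S$ cancel, and $h\le1/2$. Hence
$\sum_{S\in\CR}\mu_S\le6g$, and~\eqref{eq:W} yields
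\begin{equation}\label{eq:W-sum}
 \sum_{S\in\CR}W_S\le10\,g .
\end{equation}

\emph{Passing through the dropped clusters.}
Fix $S\in\CR$. For every cluster $A$ with $\widehat A=S$, put
\[
 y_A=\exp\bigl(-2h(A^\uparrow)\bigr)\,B_A(q_S).
\]
Since $h(S)=0$, inequality~\eqref{eq:children} shows that the values $y_A$ of
the children of $S$ sum to at most $W_S$. Now let $A$ be a dropped cluster with
$\widehat A=S$. Then $p(A)\le1/2$ and $h(A)=h(A^\uparrow)+p(A)$.
Using~\eqref{eq:children}, \eqref{eq:growth} and $1+2p(A)\le\exp(2p(A))$, we get
\[
 \sum_{A':\,A'^\uparrow=A}y_{A'}
 \le\exp\bigl(-2h(A)\bigr)\Bigl(\bigl(1+2p(A)\bigr)B_A(q_S)+2g_A\Bigr)
 \le y_A+2g_A .
\]
Start with the children of $S$, and repeatedly replace a dropped cluster by its
children. Replacing $A$ increases the sum of the values $y$ by at most $2g_A$.
The process ends with the retained clusters $A$ that have $\widehat A=S$. Since
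$h\le1/2$, each of these satisfies $B_A(q_S)\le3y_A$. Therefore
\[
 \sum_{A\in\CR':\,\widehat A=S}B_A(q_S)
 \le3W_S+6\sum_{A\notin\CR:\,\widehat A=S}g_A .
\]
Summing over $S\in\CR$ and using~\eqref{eq:W-sum} gives
$\sum_{A\in\CR'}B_A(q_{\widehat A})\le36g$. Moreover,
$\sum_{A\in\CR'}B_A(q_A)\le10g$ by~\eqref{eq:W-sum}, because $B_A(q_A)\le W_A$.
The lemma now follows from~\eqref{eq:triangle}.
\end{proof}

\subsection{Quality of the Tree}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Algorithm~\ref{alg:tree} to the decomposition of Lemma~\ref{lem:laminar}.
In view of Lemma~\ref{lem:dominate}, only the upper bound on $\mincut_T$
remains. Fix $X\subseteq\Gamma$, and choose $C\subseteq V$ with $C\cap\Gamma=X$
and $b(C)=\mincut_G(X)$. Let $d(u,v)=1$ if $C$ contains exactly one of $u,v$,
and let $d(u,v)=0$ otherwise.

For a cluster $S$, at least one of $S\cap C$ and $S\setminus C$ is light in $S$.
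Call it $Z$, and let $c_S$ be a terminal in $S\setminus Z$. For a leaf, this is
its unique terminal. By Lemma~\ref{lem:laminar},
\[
 g_S=\nu_S(Z)\le16\cut_S(Z)=16\cut_S(S\cap C).
\]
The clusters of one level are disjoint, so each level contributes at most
$16\,b(C)$ to $g$. Thus $g\le16(L+1)\,b(C)$.

Take the vertices $q_A$ of Lemma~\ref{lem:tree}. The set
$\{A\in\CR:q_A\in C\}$ contains exactly the terminals of $X$. It defines a cut
of $T$ of weight
\[
 \sum_{A\in\CR'}b(A)\,d(q_A,q_{\widehat A})\le46g\le736(L+1)\mincut_G(X).
 \qedhere
\]
\end{proof}

\section{An $O(\log k)$ Bound for Flows in Minor-Free Graphs}\label{sec:minor}

In this section $G$ is $H$-minor-free with integer weights, and $\gamma$ is the
constant of Theorem~\ref{thm:kpr}, which we may take to be an integer. We
replace exact minimization of $\Phi$ by local search. As in~\cite{ACKT26}, an
approximation algorithm looks for an improving swap, and its failure to find one
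certifies the inequalities that we need.

Call a cluster $S$ \emph{prepared} if
\begin{equation}\label{eq:prepared}
 p(S)\beta_S(Z)\le12\gamma\cut_S(Z)\qquad\text{for every $Z$ that is light in $S$.}
\end{equation}
The root is prepared because it has no boundary.

\begin{lemma}\label{lem:local}
Given a prepared cluster $S$ of level $i\ge1$, one can find in time polynomial
in $n+M$ an admissible partition $\CP_S$ with the following properties.
\begin{enumerate}
\item If $p(S)\le1/2$, then $\xi_S(S)\le2p(S)\,b(S)$.
\item Every child of $S$ is prepared.
\item For every metric $d$ there is a vertex $c_S\in S$ with
$\sum_{v\in S}\nu_S(v)\,d(v,c_S)\le56\gamma^2\vol_d(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=2^{i-1}$. For a part $A$ with $\nt A\ge1$ and $b(A)>0$, define
\[
 \pi_A(v)=p(A)\Bigl(\beta_A(v)+\frac{b(A)}{\nt A}\,[v\in\Gamma]\Bigr)
 \qquad(v\in A).
\]
Start with $\CP=\{S\}$ if $p(S)\le1/2$, and with the partition into singletons
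otherwise. Then proceed as follows.
\begin{enumerate}
\item[(i)] For every part $A$ with $\nt A\ge1$ and $b(A)>0$, apply
Theorem~\ref{thm:kpr} to $G[A]$ with weights $\pi_A$ and $\alpha=3$. If a set
$Z$ is returned, perform the $Z$-swap and go back to~(i).
\item[(ii)] Put $\nu=\xi_\CP+p(S)\beta_S$. If $\nu(S)>0$, apply
Theorem~\ref{thm:kpr} to $G[S]$ with weights $\nu$ and $\alpha=28\gamma$. If a
set is returned, let $Z$ be a side of the corresponding cut that is light in
$S$, perform the $Z$-swap and go back to~(i).
\item[(iii)] Return $\CP_S=\CP$.
\end{enumerate}
Both sides of a returned cut have positive vertex weight, so both are nonempty.

Consider step~(i). For $Z\subseteq A$ write
\[
 y=\beta_A(Z)/b(A),\qquad z=\nt Z/\nt A,\qquad u=y(1-z)+z(1-y).
\]
We have $\pi_A(Z)=p(A)b(A)(y+z)$ and $\pi_A(A)=2p(A)b(A)$. The identities
\[
 (y+z)(2-y-z)=u+y(1-y)+z(1-z)=2u-(y-z)^2
\]
then give
\begin{equation}\label{eq:sandwich}
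 \tfrac12\,p(A)b(A)\,u\le\frac{\pi_A(Z)\,\pi_A(A\setminus Z)}{\pi_A(A)}
 \le p(A)b(A)\,u .
\end{equation}
In this notation, Lemma~\ref{lem:swaps}(a) reads
$\Delta\Phi\le3\cut_A(Z)-p(A)b(A)\,u$. By~\eqref{eq:sandwich}, this is negative
for a returned set.

In step~(ii), the chosen set satisfies $\nu(Z)>28\gamma\cut_S(Z)$. By
Lemma~\ref{lem:swaps}(b) and~\eqref{eq:prepared},
\[
 \Delta\Phi\le4\cut_S(Z)+2p(S)\beta_S(Z)-\nu(Z)
 \le(4+24\gamma)\cut_S(Z)-\nu(Z)<0 .
\]
Every swap therefore decreases $\Phi$. The number $m\Phi$ is an integer between
$0$ and $4mM$, and $m<k$. Hence there are at most $4kM$ swaps, and the running
time is polynomial in $n+M$. Property~1 follows from the choice of the initial
partition and~\eqref{eq:slow-test}.

For Property~2, let $A$ be a child of $S$. If $b(A)=0$, there is nothing to
prove. Otherwise the last execution of step~(i)
certified~\eqref{eq:certificate} for $G[A]$ and $\pi_A$. Apply it to the cut
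metric of a set $Z$ that is light in $A$. Together with~\eqref{eq:sandwich},
this gives $p(A)b(A)\,u\le6\gamma\cut_A(Z)$. Since $z\le1/2$, we have
$u\ge y/2$, and so $p(A)\beta_A(Z)\le12\gamma\cut_A(Z)$.

Property~3 is trivial if $\nu_S(S)=0$. Otherwise choose $c_S$ at random,
taking each vertex $v$ with probability $\nu_S(v)/\nu_S(S)$. The expectation of
$\sum_v\nu_S(v)\,d(v,c_S)$ is twice the left-hand side
of~\eqref{eq:certificate} for $\pi=\nu_S$. By the last execution of step~(ii),
it is at most $2\gamma\cdot28\gamma\vol_d(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Apply Lemma~\ref{lem:local} from the root downwards. This takes at most $kL$
calls and produces a slow laminar decomposition in which all clusters are
prepared. Let $T$ be the output of Algorithm~\ref{alg:tree}. By
Lemma~\ref{lem:dominate}, demands routable in $G$ are routable in $T$.

Conversely, let $D$ be routable in $T$ with congestion one, and let $d$ be a
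metric on $V$. For a non-leaf cluster $S$, take $c_S$ from
Lemma~\ref{lem:local}. For a leaf $S$ with terminal $t$, the sets
$Z_r=\{v\in S:d(v,t)>r\}$ with $r\ge0$ contain no terminal, so they are light in
$S$. With $c_S=t$, \eqref{eq:prepared} and the triangle inequality give
\[
 g_S=\int_0^\infty\beta_S(Z_r)\,dr
 \le12\gamma\int_0^\infty\cut_S(Z_r)\,dr\le12\gamma\vol_d(S).
\]
The clusters of one level are disjoint, so $g\le56\gamma^2(L+1)\vol_d(V)$.

Take the vertices $q_A$ of Lemma~\ref{lem:tree}. For terminals $s,t$, the
distance $d(s,t)$ is at most the sum of $d(q_A,q_{\widehat A})$ over the edges
$A\widehat A$ of the $s$--$t$ path in $T$. The total demand using the edge
$A\widehat A$ is at most $b(A)$. Consequently,
\[
 \sum_{\{s,t\}}D(s,t)\,d(s,t)\le\sum_{A\in\CR'}b(A)\,d(q_A,q_{\widehat A})
 \le46\cdot56\,\gamma^2(L+1)\vol_d(V).
\]
By Theorem~\ref{thm:duality}, $D$ is routable in $G$ with congestion
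$O(\gamma^2\log k)$.
\end{proof}

\section{Tightness on the Grid}\label{sec:lower}

The bound $\Omega(\log n)$ is not new. Henzinger, M\"unk and
R\"acke~\cite{HMR25} derive it from oblivious routing, for which logarithmic
lower bounds on grids go back to~\cite{BL99,MMVW97}. We give a direct proof
that uses the same idea of placing demands at all scales.

\begin{theorem}\label{thm:lower}
Let $G$ be the $N\times N$ grid with unit weights, where $N=2^J$ and $J\ge1$,
and let $\Gamma=V$. Every tree cut sparsifier of $G$ has quality at least
$3J/256$.
\end{theorem}

\begin{proof}
For $Y\subseteq V$ put $s(Y)=\min\{|Y|,|V\setminus Y|\}$. We use the
isoperimetric inequality
\begin{equation}\label{eq:iso}
 b(Y)\ge\sqrt{s(Y)},
\end{equation}
which is proved in Appendix~\ref{app:iso}.

Let $T$ be any tree cut sparsifier of $G$. Root it and list the terminals in
preorder. For each $j=1,\ldots,J$, divide the list into consecutive blocks of
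$4^j$ terminals, and place demand $8^{-j}$ on every pair within a block. Let $D$
be the sum of these $J$ demands, and let $D(Y)$ be the total demand between $Y$
and $V\setminus Y$.

Suppose that $Y$ is an interval of the list, and write $s=s(Y)$. At scale $j$,
each vertex has total demand at most $2^{-j}$. Moreover, $Y$ splits at most two
blocks, and each of them contributes at most $2^j/4$. Hence
\[
 D(Y)\le\sum_{j=1}^J\min\{s2^{-j},2^j\}\le4\sqrt s\le4b(Y).
\]
The terminals below an edge $f$ of $T$ form an interval $Y_f$, and the weight of
$f$ is at least $\mincut_T(Y_f)\ge b(Y_f)$. Now let $X\subseteq V$ be arbitrary,
and take a minimum cut of $T$ separating $X$ from $V\setminus X$. Every pair
separated by $X$ is separated by $Y_f$ for some edge $f$ of this cut. Therefore
\begin{equation}\label{eq:demand-tree}
 D(X)\le4\mincut_T(X)\qquad\text{for all }X\subseteq V.
\end{equation}

At most $4^j/4$ vertices have grid distance less than $2^j/4$ from a given
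vertex. The demands of scale $j$, weighted by grid distance, thus sum to at
least
\[
 \frac{N^2}{2}\cdot\frac{3\cdot4^j}{4}\cdot8^{-j}\cdot\frac{2^j}{4}
 =\frac{3N^2}{32}.
\]
There are $2(N-1)$ straight cuts between consecutive rows or columns, each of
weight $N$. The grid distance of two vertices is the number of straight cuts
separating them. Some straight cut $X$ therefore has $D(X)\ge3NJ/64$.
By~\eqref{eq:demand-tree}, $\mincut_T(X)\ge(3J/256)\,b(X)$.
\end{proof}

\paragraph{AI Disclosure.}
The new results and the text of this paper were produced by an AI system.

\appendix
\section{Omitted Proofs}

\subsection{Lemma~\ref{lem:dominate}}\label{app:dominate}

The clusters containing a vertex $v\in V$ form a path starting at the root. Map
$v$ to the lowest retained cluster on this path. A terminal is mapped to its
leaf. For $A\in\CR$, a vertex belongs to $A$ if and only if its image lies in
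the subtree of $T$ rooted at $A$. Hence the path of $T$ between the images of
$u$ and $v$ uses the edge $A\widehat A$ if and only if exactly one of $u,v$
belongs to $A$.

Take a cut of $T$ that separates $X$ from $\Gamma\setminus X$, and place every
vertex of $G$ on the side of its image. This gives a cut of $G$ separating the
same terminals. Each of its edges is counted in $b(A)$ for some edge
$A\widehat A$ of the tree cut. Thus $\mincut_G(X)\le\mincut_T(X)$.

The load that a demand places on the edge $A\widehat A$ equals the total demand
between $A$ and $V\setminus A$. If the demand is routable in $G$ with congestion
one, this is at most $b(A)$. \qed

\subsection{Inequality~\eqref{eq:iso}}\label{app:iso}

Call a row or column \emph{mixed} if it meets both $Y$ and $V\setminus Y$. If
there are $r$ mixed rows and $c$ mixed columns, then $b(Y)\ge r+c$. If $r=N$ or
$c=N$, this is at least $N\ge\sqrt{s(Y)}$. Otherwise some row and some column
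are not mixed. Every row meets every column, so all rows and columns that are
not mixed lie on the same side of the cut. The other side is contained in the
intersections of mixed rows with mixed columns. Hence $s(Y)\le rc\le b(Y)^2$.
\qed

\begin{thebibliography}{99}

\bibitem{ACKT26}
S.~Atalig, M.~Chrobak, P.~Kolman, and H.~R. Tiwary.
Sublinear approximations for spanning tree congestion.
arXiv:2611.06209, 2026.

\bibitem{BFK14}
N.~Bansal, U.~Feige, R.~Krauthgamer, K.~Makarychev, V.~Nagarajan, J.~Naor, and
R.~Schwartz.
Min-max graph partitioning and small set expansion.
\emph{SIAM J. Comput.}, 43(2), 2014.

\bibitem{BJS26}
N.~Bansal, A.~Jambulapati, and T.~Saranurak.
Expander decomposition with almost optimal overhead.
In \emph{ICALP}, 2026. arXiv:2602.15015.

\bibitem{BL99}
Y.~Bartal and S.~Leonardi.
On-line routing in all-optical networks.
\emph{Theoret. Comput. Sci.}, 221, 1999.

\bibitem{BKR03}
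M.~Bienkowski, M.~Korzeniowski, and H.~R\"acke.
A practical algorithm for constructing oblivious routing schemes.
In \emph{SPAA}, 2003.

\bibitem{FHL08}
U.~Feige, M.~Hajiaghayi, and J.~R. Lee.
Improved approximation algorithms for minimum weight vertex separators.
\emph{SIAM J. Comput.}, 38(2), 2008.

\bibitem{HO26}
A.~Haqi and S.~Oveis Gharan.
On thin perfect matchings up to polylogarithmic factors.
arXiv:2606.01330, 2026.

\bibitem{HHR03}
C.~Harrelson, K.~Hildrum, and S.~Rao.
A polynomial-time tree decomposition to minimize congestion.
In \emph{SPAA}, 2003.

\bibitem{HMR25}
M.~Henzinger, R.~M\"unk, and H.~R\"acke.
An improved quality hierarchical congestion approximator in near-linear time.
arXiv:2511.03716, 2025.

\bibitem{Iri71}
M.~Iri.
On an extension of the maximum-flow minimum-cut theorem to multicommodity flows.
\emph{J. Oper. Res. Soc. Japan}, 13, 1971.

\bibitem{KPR93}
P.~Klein, S.~A. Plotkin, and S.~Rao.
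Excluded minors, network decomposition, and multicommodity flow.
In \emph{STOC}, 1993.

\bibitem{Lee26}
T.~Lee.
Finding and certifying weighted minimum cuts with cut queries.
arXiv:2611.03107, 2026.

\bibitem{MMVW97}
B.~M. Maggs, F.~Meyer auf der Heide, B.~V\"ocking, and M.~Westermann.
Exploiting locality for data management in systems of limited bandwidth.
In \emph{FOCS}, 1997.

\bibitem{OK71}
K.~Onaga and O.~Kakusho.
On feasibility conditions of multicommodity flows in networks.
\emph{IEEE Trans. Circuit Theory}, 18(4), 1971.

\bibitem{Rab08}
Y.~Rabinovich.
On average distortion of embedding metrics into the line.
\emph{Discrete Comput. Geom.}, 39(4), 2008.

\bibitem{Rae02}
H.~R\"acke.
Minimizing congestion in general networks.
In \emph{FOCS}, 2002.

\bibitem{Rae08}
H.~R\"acke.
Optimal hierarchical decompositions for congestion minimization in networks.
In \emph{STOC}, 2008.

\bibitem{RS14}
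H.~R\"acke and C.~Shah.
Improved guarantees for tree cut sparsifiers.
In \emph{ESA}, 2014.

\end{thebibliography}
\end{document}
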